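\documentclass[12pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\numberwithin{equation}{section}
\def\RR{\mathbb R}
\def\si{\sigma}
\def\ka{\kappa}
\def\ep{\varepsilon}
\def\ph{\varphi}
\def\K{\mathscr K}
\def\G{\mathscr G}
\DeclareMathOperator{\tr}{tr}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\Av}[1]{\big\langle #1\big\rangle}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Pro}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Exa}[Thm]{Example}

\title{Which conductivities are realizable by porous\\ multiphase composites?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove an upper bound for the effective conductivity of a mixture of any number of isotropic conductors. It holds in every dimension and for every microstructure. It contains the Hashin-Shtrikman bound, and improves it when the best of three or more conductors is scarce. In dimension two it is Nesi's bound, which rests on the positivity of the determinant of the matrix-valued electric field. That positivity fails in dimension three, and we replace it by a trial field obtained from a fully nonlinear elliptic equation. When one phase is void, we deduce the whole set of three-dimensional effective tensors, anisotropic ones included, on an explicit range of volume fractions. This range is exactly the one on which the bound associated with the poorest non-void phase is attained.
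\end{abstract}

\noindent{\bf Keywords:} Conductivity, Multiphase composites, Optimal bounds, $G$-closure

\medskip\noindent{\bf Mathematics Subject Classification:} 35B27, 74Q20, 35J60

\section{Introduction}
A central problem in the theory of composites is to find all the effective conductivities $\si^*$ which can be obtained by mixing given materials in given proportions. This set is called the $G$-closure (see, {\em e.g.}, \cite{All,Mil2}). For two isotropic phases it was determined by Murat and Tartar \cite{Tar} and by Lurie and Cherkaev \cite{LuCh}. For an isotropic mixture of any number of phases in $\RR^d$, with local conductivity $\si$, Hashin and Shtrikman \cite{HaSh} obtained
\begin{equation}\label{HS}
\frac{\si^*}{\si^*+(d-1)\,\si_{\max}}\leq\left\langle\frac{\si}{\si+(d-1)\,\si_{\max}}\right\rangle.
\end{equation}
This bound is attained if there is enough of the best conductor \cite{Mil1,GiSi,ACN,Liu}. It cannot always be optimal, since it still depends on $\si_{\max}$ when the volume fraction of that phase tends to zero. Talbot, Willis and Nesi \cite{TWN} improved it in this regime by a truncation argument.

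In dimension two, optimal bounds came from a constraint on the realizable fields: the determinant of the matrix-valued electric field has a constant sign \cite{AlNe}. This constraint underlies the bounds of Nesi \cite{Nes} and the optimal three-phase structures of \cite{Che,ChZh}. The search for constraints of this kind is one of the motivations given by Briane, Milton and Treibergs \cite{BMT} for their study of realizable electric fields. In dimension three the relevant quadratic quantity is the trace of the cofactors matrix. It may change sign even in laminates, and Briane and Nesi \cite{BrNe} obtained new bounds only for a restricted class of microstructures. The determinant may change sign as well \cite{BMN}. Recently, Cherkaev and Gibiansky \cite{ChGi2} have studied optimal isotropic three-material composites containing an ideal conductor, in the plane and in space, for which the question is the lower bound. In dimension three no duality converts lower bounds into upper bounds.

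This paper deals with the upper bound. The main point is that the sign constraint is not needed for the electric field itself. It is enough to have a trial field which satisfies it, and such a field can be built in every microstructure.

In Section~\ref{s.gen} we prove (see Theorem~\ref{thm.bound}) an anisotropic bound whose isotropic form is
\begin{equation}\label{new}
\frac{\si^*}{\si^*+(d-1)\,\ka}\leq\left\langle\frac{\si}{\min(\si,\ka)+(d-1)\,\ka}\right\rangle.
\end{equation}
Here the reference conductivity $\ka$ may be smaller than $\si_{\max}$. The trial field is derived from the Hessian matrix of a solution of a concave elliptic equation (see Proposition~\ref{pro.field}).

Section~\ref{s.por} concerns three-dimensional mixtures of void with any number of conductors. We determine their $G$-closure when the volume fraction of the poorest conductor is above an explicit threshold, and we prove that the threshold is sharp (see Theorem~\ref{thm.G}). For each composition of the solid part, this covers all sufficiently large porosities. To our knowledge, no $G$-closure with three or more isotropic phases in prescribed proportions was known in dimension three. We do not solve the multiphase problem completely: below the threshold, or without a void phase, our bounds hold but the optimal ones are not determined in general.

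\subsubsection*{Notations}
\begin{itemize}
\item $d\geq 2$, $Y:=[0,1]^d$, and $\av{\cdot}$ is the mean value on $Y$. Periodic means $Y$-periodic, and the index $\sharp$ indicates a space of periodic functions.
\item $I$ is the unit matrix, $M:N:=\tr(M^TN)$ and $|M|^2:=M:M$. For $a\in\RR$, $a_\pm:=\max(\pm a,0)$.
\item For a symmetric matrix $M$, we set $M^\circ:=M-\frac1d(\tr M)I$ and
\[
q(M,N):=\big((\tr M)I-M\big):N,\qquad
q(M):=q(M,M)=\tfrac{d-1}{d}(\tr M)^2-|M^\circ|^2.
\]
In terms of the eigenvalues of $M$, $q(M)=2\sum_{i<j}\lambda_i\lambda_j$.
\item A {\em gradient field} is a field $E\in L^2_\sharp(Y)^{d\times d}$ whose columns are gradients. A {\em Hessian field} is a field $G=\av{G}+\nabla^2\ph$, with $\av G$ symmetric and $\ph\in H^2_\sharp(Y)$. Since $(\tr G)I-G$ is divergence free, such fields satisfy
\begin{equation}\label{null}
\Av{q(G,E)}=q\big(\av G,\av E\big).
\end{equation}
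\end{itemize}

\section{The general case}\label{s.gen}
\begin{Def}\label{def.eff}
The effective conductivity of a nonnegative function $\si\in L^\infty_\sharp(Y)$ is the symmetric matrix $\si^*$ given by
\[
\si^*\xi\cdot\xi:=\inf\left\{\Av{\si\,|\xi+\nabla u|^2}:u\in H^1_\sharp(Y)\right\},\quad\mbox{for }\xi\in\RR^d.
\]
\end{Def}
In particular, we have
\begin{equation}\label{var}
0\leq\si^*\leq\av\si I\qquad\mbox{and}\qquad\si^*\av E:\av E\leq\Av{\si|E|^2}\quad\mbox{for any gradient field }E.
\end{equation}

\subsection{An upper bound in any dimension}
For $\ka>0$, $s\geq0$ and $f\in[0,1)$, define
\[
h_\ka(s):=\frac{d\,s}{\min(s,\ka)+(d-1)\,\ka},
\]
\begin{equation}\label{K}
\K(\ka,f):=\left\{A=A^T:\ 0\leq A\leq\ka fI,\quad\tr\big[(I-A/\ka)^{-1}\big]\leq\frac{d-f}{1-f}\right\}.
\end{equation}
The set $\K(\ka,f)$ is the two-phase $G$-closure \cite{Tar,LuCh} of void and of the conductor $\ka$, the latter having volume fraction $f$.

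\begin{Thm}\label{thm.bound}
Let $\si\in L^\infty_\sharp(Y)$ be nonnegative, and let $\ka>0$ be such that $f:=\av{h_\ka(\si)}<1$. Then, $\si^*$ belongs to $\K(\ka,f)$. In particular, if $\si^*=aI$, then
\begin{equation}\label{iso}
a\leq\ka\,\frac{(d-1)f}{d-f}.
\end{equation}
\end{Thm}

\begin{Rem}
Inequality \eqref{iso} is a rewriting of \eqref{new}, and reduces to \eqref{HS} for $\ka=\si_{\max}$. For $s\geq\ka$ we have $h_\ka(s)=s/\ka$. So the bound counts a unit volume of a better conductor $s$ as a volume $s/\ka$ of the conductor $\ka$, however large $s$ may be.
\end{Rem}

\begin{Exa}
Consider phases $0\leq\si_0<\dots<\si_N$, $N\geq2$, with positive volume fractions $\theta_i$. Let $U(\ka)$ be the right-hand side of \eqref{iso}. Its left derivative at $\ka=\si_N$ satisfies
\[
\frac{\ka\,U'(\ka)}{U(\ka)}=\frac{1}{f(d-f)}\Big(\sum_{i<N}\theta_i\,h_\ka(\si_i)^2-f^2\Big).
\]
Let $\theta_N$ tend to zero, the other fractions keeping their ratios. The expression in parentheses tends to a positive variance. Hence, for small $\theta_N$, Theorem~\ref{thm.bound} is strictly better than \eqref{HS}, whether or not $\si_0$ vanishes.
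\end{Exa}

\noindent{\bf Proof of Theorem~\ref{thm.bound}.}
We use the classical translation by the null Lagrangian $q$ with Hessian trial fields (see \cite{Tar,JKO}). What is new is the choice of these fields.

Dividing $\si$ by $\ka$, we may assume that $\ka=1$. Since $h_1(s)\geq s$, the eigenvalues $a_i$ of $\si^*$ lie in $[0,f]$ by \eqref{var}. The function $r\mapsto(d-r)/(1-r)$ increases from $d$ to $\infty$ on $[0,1)$, so there is a unique $f_*\in[0,1)$ such that
\[
\sum_{i=1}^d\frac1{1-a_i}=\frac{d-f_*}{1-f_*}.
\]
We have to prove that $f_*\leq f$. Assume on the contrary that $f_*>f$. Then, the matrix $G_*:=(f_*I-\si^*)(I-\si^*)^{-1}$ is positive definite, and
\begin{equation}\label{Gstar}
\tr G_*=f_*,\qquad\si^*(I-G_*)=f_*I-G_*.
\end{equation}
Since $q(G_*)\geq0$, the matrix $B:=G_*^\circ$ satisfies $|B|^2\leq\frac{d-1}d$. Set
\[
\Phi(M):=\si^*(I-M):(I-M)+q(M).
\]
Expanding and using \eqref{Gstar}, we find that for any $c\in\RR$,
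\begin{equation}\label{Phi}
\Phi(G_*+cI)=(d-1)f_*+c^2\big(\tr\si^*+d(d-1)\big)\geq(d-1)f_*.
\end{equation}

Let $t:=\min(h_1(\si),1)$, and let $t_n$ be smooth periodic functions with values in $[0,1]$ which converge to $t$ in $L^1(Y)$. Proposition~\ref{pro.field} below provides Hessian fields $G_n$ such that
\[
\av{G_n}^\circ=B,\qquad t_n\leq\tr G_n\leq1,\qquad-\tfrac1n\leq q(G_n)\leq\tfrac{d-1}d\,t_n^2.
\]
Any symmetric matrix $G$ satisfies
\begin{equation}\label{ident}
\si\,|I-G|^2+q(G)=\si\big(d-1+(1-\tr G)^2\big)+(1-\si)\,q(G).
\end{equation}
Therefore, by \eqref{Phi}, \eqref{var} and \eqref{null},
\begin{align*}
(d-1)f_*&\leq\Phi\big(\av{G_n}\big)\leq\Av{\si\,|I-G_n|^2+q(G_n)}\\
&\leq\Big\langle\si\big(d-1+(1-t_n)^2\big)+\tfrac{d-1}d\,(1-\si)_+\,t_n^2+\tfrac1n(\si-1)_+\Big\rangle.
\end{align*}
The last integrand converges in $L^1(Y)$. Where $\si\geq1$ we have $t=1$, and the limit is $(d-1)\si$. Where $\si<1$ we have $t=d\si/(\si+d-1)$, and the limit is
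\[
d\si-2\si t+\tfrac1d(\si+d-1)\,t^2=\si(d-t)=(d-1)\,t.
\]
In both cases it equals $(d-1)h_1(\si)$. This gives $f_*\leq f$, a contradiction.\qed

\subsection{Hessian fields with a sign constraint}
The usual proof of \eqref{HS} takes a Hessian field with prescribed trace $t$, and then the sign of $q(G)$ is not controlled. We allow the trace to exceed $t$ where this is needed to keep $q(G)$ essentially nonnegative. A maximum principle shows that the trace never has to exceed $1$.

\begin{Pro}\label{pro.field}
Let $t$ be a smooth periodic function with values in $[0,1]$, let $B$ be a symmetric trace free matrix with $|B|^2\leq\frac{d-1}d$, and let $\eta\in(0,1]$. Then, there exists a continuous Hessian field $G$ such that $\av G^\circ=B$ and
\begin{equation}\label{field}
t\leq\tr G\leq1,\qquad-\eta\leq q(G)\leq\tfrac{d-1}d\,t^2\qquad\mbox{everywhere in }\RR^d.
\end{equation}
In particular, $|G|^2=(\tr G)^2-q(G)\leq2$.
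\end{Pro}

We will use the following standard facts.
\begin{itemize}
\item[$(a)$] Let $F(M,x)$ be Lipschitz continuous, periodic in $x$, and uniformly elliptic in the symmetric matrix $M$. Then, there is a constant $\lambda$ for which $F(\nabla^2\ph,x)=\lambda$ has a periodic viscosity solution $\ph$ (see \cite{Eva}). If $F$ is also concave in $M$, then $\ph$ is of class $C^2$ (see \cite{CaCa}, Theorems~6.6 and~8.1).
\item[$(b)$] Let $P(M)$ be uniformly elliptic with $P(0)=0$. The viscosity inequality $P(\nabla^2w)\geq0$ is preserved by uniform limits. A solution of it which attains its maximum in a connected open set is constant there (see \cite{CaCa}, Propositions~2.9 and~4.9).
\end{itemize}

\noindent{\bf Proof of Proposition~\ref{pro.field}.}
Set $\beta:=\big(\frac{d-1}d+\eta\big)^{-1/2}$ and $k:=\beta\big(\frac{d-1}d\big)^{1/2}<1$. Define
\[
F(M,x):=\tr M-\max\big(t(x),\beta|M^\circ|\big).
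\]
If $N\geq0$, then $q(N)\geq0$, that is $\beta|N^\circ|\leq k\tr N$. It follows that
\[
(1-k)\tr N\leq F(M+N,x)-F(M,x)\leq(1+k)\tr N.
\]
Thus $F$ is uniformly elliptic. It is also concave in $M$, and $F(M+cI,x)=F(M,x)+dc$. Applying $(a)$ to $F(B+\cdot\,,x)$, we obtain $c\in\RR$ and a periodic $\ph\in C^2(\RR^d)$ such that the field $G:=cI+B+\nabla^2\ph$ solves
\begin{equation}\label{eq}
\tr G=\max\big(t,\beta|G^\circ|\big)\quad\mbox{in }\RR^d.
\end{equation}
Hence, $\tr G\geq t$ and $q(G)\geq-\eta(\tr G)^2$. At each point, either $\tr G=t$ and then $q(G)\leq\frac{d-1}dt^2$, or $\tr G=\beta|G^\circ|$ and then $q(G)\leq0$. It remains to prove that $\tr G\leq1$.

Assume that the open set $O:=\{\tr G>1\}$ is not empty. The concave function $F_0(M):=\tr M-\beta|M^\circ|$ satisfies $F_0(G)\geq0$ in $\RR^d$ and $F_0(G)=0$ in $O$. Let $\ph_r(x)$ and $G_r(x)$ be the means of $\ph$ and $G$ on the ball of center $x$ and radius $r$. Jensen's inequality gives $F_0(G_r)\geq0$. So the uniformly elliptic operator $P(M):=\tr M+\beta|M^\circ|$ satisfies
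\[
P\big(\nabla^2(\ph_r-\ph)\big)=P(G_r-G)\geq F_0(G_r)-F_0(G)\geq0\quad\mbox{in }O.
\]
As $r\to0$, the function $2(d+2)\,r^{-2}(\ph_r-\ph)$ converges uniformly to $\Delta\ph=\tr G-dc$. By the homogeneity of $P$ and by $(b)$, we get $P(\nabla^2\tr G)\geq0$ in $O$ in the viscosity sense.

The set where the periodic function $\tr G$ attains its maximum is non-empty, closed and contained in $O$. By $(b)$ it is also open, so $\tr G$ is constant. Then $\ph$ is constant, and \eqref{eq} yields $\tr G=\max(t,\beta|B|)\leq1$. This contradicts $O\neq\emptyset$.\qed

\begin{Rem}
The same fields give the lower bound of Nesi's type. Assume that $\si$ is bounded below by a positive constant and that $\si^*=aI$. Take $B=0$, and use the divergence free field $J:=(1-\tr G)I+G$ in the dual variational principle. Since $|J|^2=1+(d-1)(1-\tr G)^2-q(G)$, the proof of Theorem~\ref{thm.bound} applies to $\si^{-1}|J|^2+\ka^{-1}q(G)$ with $t:=\min\big(\frac{d\ka}{\si+(d-1)\ka},1\big)$. It yields
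\[
\frac1{a+(d-1)\,\ka}\leq\left\langle\frac1{\si+(d-1)\min(\si,\ka)}\right\rangle,\quad\mbox{for any }\ka>0.
\]
\end{Rem}

\section{The porous case}\label{s.por}
From now on $d=3$. We fix conductivities $0=\si_0<\si_1<\dots<\si_N$ and positive volume fractions $\theta=(\theta_0,\dots,\theta_N)$ with sum $1$. As is customary \cite{All}, void is understood as the limit of a poor conductor.

\begin{Def}\label{def.G}
The $G$-closure $\G_\theta$ is the set of the limits of effective conductivities $(\si^n)^*$, where $\si^n$ is a periodic function taking the values $\ep_n,\si_1,\dots,\si_N$, with $0\leq\ep_n\to0$, on sets whose volume fractions converge to $\theta_0,\dots,\theta_N$.
\end{Def}

\subsection{Characterization of the $G$-closure}
\begin{Thm}\label{thm.G}
Set
\[
f:=\frac1{\si_1}\sum_{i=1}^N\theta_i\,\si_i,
\]
and assume that $f<1$. Then, $\G_\theta\subset\K(\si_1,f)$. Moreover, the following assertions are equivalent:
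\begin{itemize}
\item[$i)$] The volume fraction of the poorest conductor satisfies
\begin{equation}\label{thr}
\theta_1\geq\tfrac13\,f^2\,(4-f).
\end{equation}
\item[$ii)$] $\G_\theta=\K(\si_1,f)$. In other words, $\G_\theta$ consists of all the symmetric matrices whose eigenvalues $a_1,a_2,a_3$ satisfy
\[
0\leq a_i\leq\si_1f\qquad\mbox{and}\qquad\sum_{i=1}^3\frac{\si_1}{\si_1-a_i}\leq\frac{3-f}{1-f}.
\]
\item[$iii)$] The isotropic matrix $\dfrac{2f\si_1}{3-f}\,I$ belongs to $\G_\theta$.
\end{itemize}
\end{Thm}

\begin{Rem}
The ratio $\rho:=\theta_1/f\in(0,1]$ depends only on the composition of the solid part. Condition \eqref{thr} reads as $f\leq2-\sqrt{4-3\rho}$. Thus, for any composition, the $G$-closure is determined for all the porosities above an explicit value. Condition \eqref{thr} also holds at any given porosity if the phases $\si_2,\dots,\si_N$ are scarce enough.
\end{Rem}

\begin{Exa}
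Take $\si_1=1$, $\si_2=100$, $\theta_1=0.4$ and $\theta_2=0.001$. Then $f=1/2$ and \eqref{thr} holds. The largest isotropic effective conductivity is exactly $0.4$, while the Hashin-Shtrikman bound is about $0.466$.
\end{Exa}

In the proof of Theorem~\ref{thm.G} we normalize $\si_1=1$. A sequence as in Definition~\ref{def.G} satisfies $\av{h_1(\si^n)}\to f$, so the inclusion $\G_\theta\subset\K(1,f)$ follows from Theorem~\ref{thm.bound}. The implication $ii)\Rightarrow iii)$ is clear. The other two implications are proved in the next two subsections.

\subsection{Realizability by laminates}
Fix an orthonormal basis $(e_1,e_2,e_3)$. Laminating diagonal conductivities in the direction $e_i$ produces the harmonic mean of their $i^{\rm th}$ entries and the arithmetic means of the other entries. When all the phases are positive, any laminate of finite rank is a limit of periodic composites with the same volume fractions (see \cite{All}, Chapters~1 and~2). Both means extend continuously to nonnegative entries. We may therefore use these formulas with void to produce elements of $\G_\theta$.

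Let $S$ be the set of the points $g\in[0,1)^3$ such that $m(g):=g_1+g_2+g_3\leq1$. For $g\in S$, let $A(g)$ be the diagonal matrix with entries
\begin{equation}\label{Ag}
A_i(g):=\frac{m(g)-g_i}{1-g_i}.
\end{equation}
When only $g_i$ varies, $A_j$ is affine for $j\neq i$, and either $1/A_i$ is affine or $A_i$ vanishes identically. So if $g$ is a weighted mean of two points $g',g''\in S$ which differ only in their $i^{\rm th}$ coordinate, then $A(g)$ is the laminate of $A(g')$ and $A(g'')$ in the direction $e_i$, with the same weights. We call this operation a {\em splitting} of $g$. We single out two kinds of points:
\begin{itemize}
\item the {\em solid} points, $m(g)=1$, for which $A(g)=I$;
\item the {\em plate} points, which have at most one non-zero coordinate $g_i$, and for which $A(g)=m(g)\,(I-e_i\otimes e_i)$ is a simple laminate of void and of the phase $1$.
\end{itemize}
In both cases $m(g)$ is the volume fraction of the phase $1$. A {\em decomposition} of $g$ is a finite succession of splittings ending at solid and plate points. Its {\em plate content} $\Pi$ is the weighted sum of $m$ over the final plate points.

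\bigskip\noindent{\bf Proof of Theorem~\ref{thm.G}, $i)\Rightarrow ii)$.}
First let $A\in\K(1,f)$ give equality in the trace inequality of \eqref{K}. In a basis of eigenvectors we have $A=A(g)$, where $g_i:=(f-a_i)/(1-a_i)\in[0,f]$ and $m(g)=f$. By Lemma~\ref{lem.split} below and by \eqref{thr}, $g$ has a decomposition such that
\begin{equation}\label{enough}
\Pi\geq f(1-f)\big(1-\tfrac f3\big)\geq f-\theta_1=\sum_{j\geq2}\theta_j\si_j.
\end{equation}
This decomposition realizes $A$ as a laminate of void and of the phase $1$. Since $m$ is affine, the phase $1$ has volume fraction $f$.

We now imitate some of the plates by thinner plates of the better conductors, an idea used in the plane in \cite{ChGi1,Che}. At each final plate point and for each $j\geq2$, remove the proportion $\theta_j\si_j/\Pi$ of the phase $1$. Replace it by a layer of the phase $\si_j$ which is $\si_j$ times thinner, and fill the remaining space with void. This is possible by \eqref{enough}. The arithmetic mean of each simple laminate is unchanged and its harmonic mean remains zero, so the effective conductivity is still $A$. The phase $\si_j$ now has volume fraction $\theta_j$, and the phase $1$ has volume fraction $f-\sum_{j\geq2}\theta_j\si_j=\theta_1$. Hence, $A\in\G_\theta$.

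Next, the eigenvalues can be lowered independently. Laminate a diagonal matrix in the direction $e_i$ with a vanishing proportion of void. In the limit this replaces $a_i$ by $0$, and changes neither the other entries nor the volume fractions. Laminating the result with the initial matrix in a direction $e_j$, $j\neq i$, then replaces $a_i$ by any number in $[0,a_i]$.

Finally, let $A$ be any element of $\K(1,f)$. The matrix $fI$ violates the trace inequality, so the segment from $A$ to $fI$ contains a matrix giving equality. This matrix is realized by the first step, and lowering its eigenvalues gives $A\in\G_\theta$.\qed

\begin{Lem}\label{lem.split}
Any $g\in S$ with $m(g)=f<1$ has a decomposition with $\Pi\geq f(1-f)(1-f/3)$.
\end{Lem}
\begin{proof}
{\it Points with a zero coordinate.} Consider $(x,z,0)$ with $x+z<1$. If $x,z\leq\frac12$, split both coordinates between $0$ and $\frac12$. If one of them, say $x$, exceeds $\frac12$, split $z$ between $0$ and $1-x$. The plate contents are respectively $x+z-4xz$ and $x(1-x-z)/(1-x)$. In both cases
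\begin{equation}\label{two}
\Pi=\frac{x\,(1-x-z)+z\,(1-2x)_+^2}{1-x}\qquad\mbox{and}\qquad\Pi\geq(x+z)(1-x-z).
\end{equation}

\noindent{\it Points of the cube $[0,\frac13]^3$.} Split each coordinate between $0$ and $\frac13$. One vertex of the cube is solid, and the others are decomposed as above. The resulting plate content is
\[
Q(g):=m(g)-4\,(g_1g_2+g_1g_3+g_2g_3)+9\,g_1g_2g_3,
\]
since $Q$ is affine in each variable and has the correct values at the vertices. As $4-9g_i>0$, replacing two unequal coordinates by their mean decreases $Q$. So the minimum of $Q$ on the section $\{m=f\}$ of the cube is attained at $\frac f3(1,1,1)$, where $Q=f(1-f)(1-f/3)$.

\medskip\noindent{\it The other points.} Assume that the largest coordinate is $x:=g_1>\frac13$. Keep it fixed, and apply the first construction to the pair $(g_2,g_3)/(1-x)$, whose sum is $\mu:=(f-x)/(1-x)\in[0,1)$. We obtain solid points, together with points $(x,z_l,0)$ or $(x,0,z_l)$ having weights $w_l$. They satisfy
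\[
z_l\leq\max\big(x,\tfrac{1-x}2\big),\qquad\sum_lw_l\,z_l\geq(1-x)\,\mu(1-\mu)=\mu(1-f),\qquad\sum_lw_l\,(1-x-z_l)=1-f.
\]
The last equality holds because $1-m$ is affine and vanishes at the solid points. Since $z_l\leq\frac12$ whenever $x\leq\frac12$, formula \eqref{two} applies to each pair $(x,z_l)$. This gives a decomposition of $g$ with
\[
\frac\Pi{1-f}\geq\frac{x+\mu\,(1-2x)_+^2}{1-x}.
\]
We claim that the right-hand side is at least $(1+f)/3$, where $f=x+(1-x)\mu$. Both quantities are affine in $\mu$, so it is enough to consider $\mu=0$ and $\mu=1$. For $\mu=0$ the claim is $3x\geq1-x^2$, which is true. For $\mu=1$ it is obvious if $x\geq\frac12$, and otherwise it is $(3x-1)(4x-1)\geq0$. We conclude since $(1+f)/3\geq f(1-f/3)$.
\end{proof}

\begin{Rem}
The other choices $\ka=\si_j$ in Theorem~\ref{thm.bound} are also optimal on non-empty open sets of volume fractions. Set $h_i:=h_\ka(\si_i)$ and $f:=\sum_i\theta_ih_i$, and assume that $f<h_1$ and
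\[
\sum_{i>j}\theta_ih_i\leq\Big(1-\sum_{0<i<j}\theta_i\,(h_i/f)^3\Big)\,f(1-f)\big(1-\tfrac f3\big).
\]
For $0<i<j$ we have $\ka A\big(\frac{h_i}3(1,1,1)\big)=\si_iI$. Splitting the coordinates of $\frac f3(1,1,1)$ between $0$ and $h_i/3$ thus gives a laminate which attains \eqref{iso} and contains the phase $\si_i$ in the proportion $(f/h_i)^3$. Mix these laminates, with the weights $\theta_i(h_i/f)^3$, with the one of Lemma~\ref{lem.split}. Replacing plates as above then shows that \eqref{iso} is attained with the fractions $\theta$.
\end{Rem}

\subsection{Sharpness of the threshold}
\noindent{\bf Proof of Theorem~\ref{thm.G}, $iii)\Rightarrow i)$.}
Let $\si^n$ be as in Definition~\ref{def.G}, with $(\si^n)^*\to aI$ and $a:=2f/(3-f)$. Let $s_n$ be obtained from $\si^n$ by replacing $\ep_n$ with $0$. Choose smooth periodic functions $t_n$, with values in $[0,1]$, such that $t_n-1_{\{s_n\geq1\}}\to0$ in $L^1(Y)$. Let $G_n$ be given by Proposition~\ref{pro.field} with $t_n$, $B=0$ and $\eta=1/n$. Then $\av{G_n}=c_nI$ with $c_n\geq0$.

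The pairs $(s_n,G_n)$ are uniformly bounded. Up to a subsequence, $c_n\to c$ and the laws of these pairs converge weakly to a probability measure $\nu$ in the variables $(s,G)$. By \eqref{field} we have $\nu$-a.e.
\begin{equation}\label{nu}
0\leq\tr G\leq1,\qquad q(G)\geq0,\qquad\tr G=1\ \mbox{ if }s\geq1,\qquad q(G)=0\ \mbox{ if }s=0.
\end{equation}

\medskip\noindent{\it First step: Equality in the bound.}
By \eqref{var}, the symmetric bilinear form
\[
b_n(E,E'):=\av{\si^nE:E'}-(\si^n)^*\av E:\av{E'}
\]
is nonnegative on gradient fields, and it is bounded in $L^2$ uniformly in $n$. By \eqref{null},
\[
\Av{\si^n|I-G_n|^2+q(G_n)}=b_n(I-G_n,I-G_n)+(1-c_n)^2\tr(\si^n)^*+6c_n^2.
\]
By \eqref{ident} and \eqref{nu}, the left-hand side tends to $2f-\int(s-1)_+\,q(G)\,d\nu$. The sum of the last two terms tends to $2f+(3a+6)(c-f/3)^2$. Comparing the signs, we obtain
\begin{equation}\label{equal}
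b_n(I-G_n,I-G_n)\to0,\qquad c=f/3,\qquad(s-1)\,q(G)=0\quad\nu\mbox{-a.e.}
\end{equation}

\medskip\noindent{\it Second step: $H_n:=(s_n-1)\,G_n$ is asymptotically a Hessian field.}
By \eqref{nu} and \eqref{equal},
\[
\si^n(I-G_n)-s_n\big((\tr G_n)I-G_n\big)\to0\ \mbox{ in }L^2(Y),\qquad(1-c_n)(\si^n)^*-2c_nI\to0.
\]
Let $E_n$ be any sequence of gradient fields which is bounded in $L^2$. Then \eqref{null}, \eqref{equal} and the Cauchy-Schwarz inequality for $b_n$ give
\begin{equation}\label{orth}
\Av{q(H_n,E_n)}=b_n(I-G_n,E_n)+o(1)\to0.
\end{equation}
Constant fields $E_n$ show that $\av{H_n}\to0$.

Let $L_n$ be the Hessian field with $\av{L_n}=\av{H_n}$ and $\tr L_n=\tr H_n$. It is bounded in $L^4$ by the Calder\'on-Zygmund inequality. Since $H_n-L_n$ is trace free, \eqref{null}, \eqref{equal} and \eqref{orth} imply that
\[
-\Av{|H_n-L_n|^2}=\Av{q(H_n-L_n)}=\Av{q(H_n)}-2\,\Av{q(H_n,L_n)}+q\big(\av{H_n}\big)\to0.
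\]
By interpolation, $H_n-L_n\to0$ in $L^3$.

\medskip\noindent{\it Third step: $G$ has rank at most one where $s\neq1$.}
The determinant is a null Lagrangian and $\av{L_n}\to0$, so
\[
\Av{\det(G_n+L_n)+\det(G_n-L_n)-2\det G_n}\to0.
\]
By the second step we may replace $L_n$ with $H_n$. Since $s^3+(2-s)^3-2=6(s-1)^2$, we get
\begin{equation}\label{det}
\int(s-1)^2\det G\,d\nu=0.
\end{equation}
Where $s\neq1$ we have $q(G)=0$, and hence the eigenvalues of $G$ satisfy
\begin{equation}\label{alg}
|G|=\tr G,\qquad\sum_{i<j}\lambda_i^2\lambda_j^2=-2\,\tr G\,\det G.
\end{equation}
Thus $\det G\leq0$ there, and \eqref{det} forces $\det G=0$. By \eqref{alg} at most one eigenvalue is non-zero, and it equals $\tr G\geq0$.

\medskip\noindent{\it Fourth step: Conclusion.}
We now know that $\nu$-a.e. either $G\geq0$ or $\tr G=1$. So for any unit vector $\xi$, Lemma~\ref{lem.max} below applied to $G_n$ yields
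\[
\int(G\xi\cdot\xi)_-^2\,d\nu\leq\int(1-\tr G)\,(G\xi\cdot\xi)_-\,d\nu=0.
\]
Therefore, $G\geq0$ $\nu$-a.e. Schur's inequality $\sum_i\lambda_i\prod_{j\neq i}(\lambda_i-\lambda_j)\geq0$ for three nonnegative numbers reads as
\[
2\,q(G)\,\tr G-9\det G\leq(\tr G)^3.
\]
Hence, the null Lagrangian $2q(G)-9\det G$ is at most $1$ where $s=1$. It vanishes where $s\neq1$ by the third step. We conclude that
\[
\theta_1=\nu(\{s=1\})\geq\int\big(2q(G)-9\det G\big)\,d\nu=12c^2-9c^3=\tfrac13f^2(4-f),
\]
which is \eqref{thr}.\qed

\bigskip
Second derivatives of a potential are harmonic wherever its Laplacian is constant. The resulting maximum principle is a familiar tool for optimal microstructures (see, {\em e.g.}, \cite{Liu}). The next lemma is an integral version of it, which can be applied to sequences.

\begin{Lem}\label{lem.max}
Let $G$ be a Hessian field with $\tr G\leq1$, and let $\xi$ be a unit vector such that $\av G\xi\cdot\xi\geq0$. Then,
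\[
\Av{(G\xi\cdot\xi)_-^2}\leq\Av{(1-\tr G)\,(G\xi\cdot\xi)_-}.
\]
\end{Lem}
\begin{proof}
Set $\psi:=1-\tr G\geq0$ and $\gamma:=\av G\xi\cdot\xi$. Complete $\xi_1:=\xi$ into an orthonormal basis $(\xi_i)$. For $r>0$, define on $L^2_\sharp(Y)$ the operators
\[
\delta_iu:=u(\cdot+r\xi_i)+u(\cdot-r\xi_i)-2u,\qquad T_r:=\Big(\sum_i\delta_i-r^3\Big)^{-1}\delta_1.
\]
The Fourier multiplier of $T_r$ takes its values in $[0,1]$. It vanishes at $k=0$, and tends to $(k\cdot\xi)^2/|k|^2$ at $k\neq0$ as $r\to0$. Hence, $w_r:=T_r\psi-\gamma$ converges to $-G\xi\cdot\xi$ in $L^2(Y)$. It is thus enough to prove that $\av{(w_r)_+^2}\leq\av{\psi\,(w_r)_+}$.

Let $\chi$ minimize the convex functional $\frac12\av{\chi\,T_r\chi}-\gamma\av\chi$ on the weakly compact set $\{0\leq\chi\leq\psi\}$, and set $v:=T_r\chi-\gamma$. The optimality conditions are
\[
\chi=0\ \mbox{ a.e. in }\{v>0\},\qquad\chi=\psi\ \mbox{ a.e. in }\{v<0\}.
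\]
In the set $\{v>0\}$ we therefore have $\big(\sum_i\delta_i-r^3\big)v=\delta_1\chi+r^3\gamma\geq0$. Multiply by $v_+$ and average. Since $\av{v_+\,\delta_iv}\leq0$, we get $v_+=0$. Consequently, $v\leq0$ and $v\,(\psi-\chi)=0$. Using $w_r-v=T_r(\psi-\chi)$ and $0\leq T_r\leq1$, we obtain
\[
\Av{(w_r)_+^2}\leq\Av{|T_r(\psi-\chi)|^2}\leq\Av{(\psi-\chi)\,T_r(\psi-\chi)}=\Av{(\psi-\chi)\,w_r}\leq\Av{\psi\,(w_r)_+}.\qedhere
\]
\end{proof}

\begin{thebibliography}{99}
\bibitem{ACN} N.~Albin, A.~Cherkaev \& V.~Nesi: ``Multiphase laminates of extremal effective conductivity in two dimensions'', {\em J. Mech. Phys. Solids}, {\bf 55} (2007), 1513--1553.
\bibitem{AlNe} G.~Alessandrini \& V.~Nesi: ``Univalent $\sigma$-harmonic mappings'', {\em Arch. Ration. Mech. Anal.}, {\bf 158} (2001), 155--171.
\bibitem{All} G.~Allaire: {\em Shape Optimization by the Homogenization Method}, Springer, 2002.
\bibitem{BMN} M.~Briane, G.W.~Milton \& V.~Nesi: ``Change of sign of the corrector's determinant for homogenization in three-dimensional conductivity'', {\em Arch. Ration. Mech. Anal.}, {\bf 173} (2004), 133--150.
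\bibitem{BMT} M.~Briane, G.W.~Milton \& A.~Treibergs: ``Which electric fields are realizable in conducting materials?'', arXiv:1301.1613 (2013).
\bibitem{BrNe} M.~Briane \& V.~Nesi: ``Is it wise to keep laminating?'', {\em ESAIM Control Optim. Calc. Var.}, {\bf 10} (2004), 452--477.
\bibitem{CaCa} L.A.~Caffarelli \& X.~Cabr\'e: {\em Fully Nonlinear Elliptic Equations}, American Mathematical Society, 1995.
\bibitem{Che} A.~Cherkaev: ``Bounds for effective properties of multimaterial two-dimensional conducting composites'', {\em Mech. Mater.}, {\bf 41} (2009), 411--433.
\bibitem{ChGi1} A.~Cherkaev \& L.~Gibiansky: ``Extremal structures of multiphase heat conducting composites'', {\em Int. J. Solids Struct.}, {\bf 33} (1996), 2609--2623.
\bibitem{ChGi2} A.~Cherkaev \& L.~Gibiansky: ``Optimal isotropic three-material conducting composites with an ideal conductor, in the plane and in space. Bounds and optimal structures'', arXiv:2611.29235 (2026).
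\bibitem{ChZh} A.~Cherkaev \& Y.~Zhang: ``Optimal anisotropic three-phase conducting composites: plane problem'', {\em Int. J. Solids Struct.}, {\bf 48} (2011), 2800--2813.
\bibitem{Eva} L.C.~Evans: ``Periodic homogenisation of certain fully nonlinear partial differential equations'', {\em Proc. Roy. Soc. Edinburgh A}, {\bf 120} (1992), 245--265.
\bibitem{GiSi} L.V.~Gibiansky \& O.~Sigmund: ``Multiphase composites with extremal bulk modulus'', {\em J. Mech. Phys. Solids}, {\bf 48} (2000), 461--498.
\bibitem{HaSh} Z.~Hashin \& S.~Shtrikman: ``A variational approach to the theory of the effective magnetic permeability of multiphase materials'', {\em J. Appl. Phys.}, {\bf 33} (1962), 3125--3131.
\bibitem{JKO} V.V.~Jikov, S.M.~Kozlov \& O.A.~Oleinik: {\em Homogenization of Differential Operators and Integral Functionals}, Springer, 1994.
\bibitem{Liu} L.P.~Liu: ``Hashin-Shtrikman bounds and their attainability for multi-phase composites'', {\em Proc. R. Soc. A}, {\bf 466} (2010), 3693--3713.
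\bibitem{LuCh} K.A.~Lurie \& A.V.~Cherkaev: ``Exact estimates of the conductivity of a binary mixture of isotropic materials'', {\em Proc. Roy. Soc. Edinburgh A}, {\bf 104} (1986), 21--38.
\bibitem{Mil1} G.W.~Milton: ``Concerning bounds on the transport and mechanical properties of multicomponent composite materials'', {\em Appl. Phys. A}, {\bf 26} (1981), 125--130.
\bibitem{Mil2} G.W.~Milton: {\em The Theory of Composites}, Cambridge University Press, 2002.
\bibitem{Nes} V.~Nesi: ``Bounds on the effective conductivity of two-dimensional composites made of $n\geq3$ isotropic phases in prescribed volume fraction: the weighted translation method'', {\em Proc. Roy. Soc. Edinburgh A}, {\bf 125} (1995), 1219--1239.
\bibitem{TWN} D.R.S.~Talbot, J.R.~Willis \& V.~Nesi: ``On improving the Hashin-Shtrikman bounds for the effective properties of three-phase composite media'', {\em IMA J. Appl. Math.}, {\bf 54} (1995), 97--107.
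\bibitem{Tar} L.~Tartar: ``Estimations fines des coefficients homog\'en\'eis\'es'', in {\em Ennio De Giorgi Colloquium}, Res. Notes in Math. {\bf 125}, Pitman, 1985, 168--187.
\end{thebibliography}
\end{document}
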